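# Bi-Lipschitz Coordinates for Metrics With Critical Integral Curvature Bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M,g)$ be a noncollapsed Riemannian manifold of dimension $n\ge3$. Suppose $\|Rm\|_{L^{n/2}}$ is small. We combine a blow-up argument modelled on the John–Nirenberg radius with a circulation inequality to construct coordinates in which $g$ is uniformly close to the Euclidean metric. It follows that graphs of $W^{2,n}$ functions are locally bi-Lipschitz to $\mathbb R^n$. We also show that $e^{nu}$ is comparable to a quasiconformal Jacobian if $\nabla u\in L^n$, or if $u$ is the logarithmic potential of a finite measure whose positive part has mass less than the sharp threshold $1$.

## 1. Introduction

This paper solves the bi-Lipschitz parametrization problem for noncollapsed metrics whose curvature is small in the scale-invariant space $L^{n/2}$.

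If small balls have volume at least $\kappa r^n$ and the curvature is bounded in $L^q$ with $q>\frac n2$, there are harmonic coordinates of definite size in which the metric is bounded in $W^{2,q}$, and hence in $C^\alpha$; see [An, Ya, Pe]. At $q=\frac n2$ this method gives no pointwise control, since $W^{2,n/2}\not\subset L^\infty$. Volume growth estimates, topological rigidity and bi-Hölder control have been obtained at this exponent under various further hypotheses [Ca, CCL, CHL]. For conformal metrics, see [ACT, DLX]. The question is whether some other coordinates make the metric bounded above and below.

For surfaces the answer is yes. Toro [To1] and Müller–Šverák [MS] parametrized surfaces with second fundamental form in $L^2$, including graphs of $W^{2,2}$ functions. Fu [Fu] and Bonk–Lang [BL] treated surfaces of bounded total curvature. The higher-dimensional results known to us need more than $A\in L^n$. Toro [To2] assumes that the flatness is square summable over scales. Martino–Rivière [MR] assume that $n$ is even and that $A$ is small in $W^{\frac n2-1,2}$.

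Our blow-up argument is modelled on the John–Nirenberg radius of Li and Zhou [LZ] (see also [Xu]). To study a collapsing conformal factor $u$, they take the largest scale on which $r^{2-n}\int_{B_r}|\nabla\log u|^2$ is small. They bound this scale below by blowing up at a weighted minimum point and applying a Liouville theorem. We use this blow-up scheme in Section 4, and our Morrey norms resemble their quantity, with the exponent $2$ replaced by $p>n-1$.

For such $p$, a one-form whose exterior derivative is small in the Morrey norm is uniformly close to an exact form. This is a Morrey version of a theorem of Bourgain and Brezis [BB]. We apply it to an orthonormal coframe, and find that a chart of distortion $2$ can be replaced by a chart of distortion almost $1$. Integrating a coframe to obtain bi-Lipschitz coordinates is an idea of Heinonen–Sullivan and Heinonen–Keith [HSu, HK], whose coframes have bounded exterior derivative.

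Throughout, $n\ge3$, $g_E$ is the Euclidean metric, $B_r$ is a geodesic ball and $D_r$ is a Euclidean ball.

**Theorem 1.1.** *Let $q>\frac{n-1}2$ and $\kappa>0$. There are positive constants $\epsilon_0(n,q,\kappa)$, $c(n,q,\kappa)$ and $C(n,q)$ with the following property. Let $B_R(o)$ have compact closure in $(M^n,g)$, let $0<\epsilon\le\epsilon_0$, and suppose that*

$$\operatorname{vol}B_r(x)\ge\kappa r^n,\qquad r^2\Big(\frac1{\operatorname{vol}B_r(x)}\int_{B_r(x)}|Rm|^q\Big)^{1/q}\le\epsilon\tag{1.1}$$

*whenever $d(o,x)+r\le R$. Then there is a diffeomorphism $F$ of $B_{cR}(o)$ onto an open subset of $\mathbb R^n$ such that*

$$|F^*g_E-g|_g\le C\epsilon .$$

*If $M$ is complete and connected and (1.1) holds for all balls, then $M$ is $(1+C\epsilon)$-bi-Lipschitz to $\mathbb R^n$.*

For $n\ge4$ the theorem is false at $q=\frac{n-1}2$; see Section 8. Hölder's inequality with $\frac{n-1}2<q<\frac n2$ gives the result at the critical exponent.

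**Corollary 1.2.** *Theorem 1.1 remains true, with $C=C(n,\kappa)$, if the second condition in (1.1) is replaced by $\|Rm\|_{L^{n/2}(B_R(o))}\le\epsilon$, or by the same bound in weak $L^{n/2}$.*

For conformal metrics our question is a case of the quasiconformal Jacobian problem of David and Semmes [DS]. Call a function $u$ on $\mathbb R^n$ **$L$-flat** if there is a quasiconformal homeomorphism $\phi$ of $\mathbb R^n$ with

$$L^{-1}e^{u}|\xi|\le|D\phi\,\xi|\le Le^{u}|\xi|\quad\text{a.e., for all }\xi\in\mathbb R^n.\tag{1.2}$$

The Jacobian $J_\phi=|\det D\phi|$ is then comparable to $e^{nu}$. If $u$ is continuous, $\phi$ is an $L$-bi-Lipschitz map from $(\mathbb R^n,e^{2u}g_E)$ onto $\mathbb R^n$. We write

$$[f]_{p,s}=\sup_{x,r}\,r^{s-\frac np}\|f\|_{L^p(D_r(x))},$$

where a function defined on a subdomain is extended by zero.

**Theorem 1.3.** *1) Let $n-1<p<n$. If $[\nabla u]_{p,1}\le\epsilon\le\epsilon_0(n,p)$, then $u$ is $(1+C\epsilon)$-flat, where $C=C(n,p)$.*

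*2) If $\|\nabla u\|_{L^n(\mathbb R^n)}\le\Lambda$, then $u$ is $L(n,\Lambda)$-flat.*

Bonk, Heinonen and Saksman [BHS1] obtained quasiconformal Jacobians from $\nabla u\in L^2$ in the plane. For $n\ge3$, the best earlier conclusion we know is the weaker strong $A_\infty$ property [BHS1, ACT].

A bubble tree decomposition allows us to treat logarithmic singularities of any admissible strength.

**Theorem 1.4.** *Let $\mu$ be a signed measure on $\mathbb R^n$ with $\mu^+(\mathbb R^n)\le\alpha<1$ and $\mu^-(\mathbb R^n)\le\beta$. Then*

$$u_\mu(x)=\int\log\frac{1+|y|}{|x-y|}\,d\mu(y)$$

*is $L(n,\alpha,\beta)$-flat.*

The threshold is sharp, because $|x|^{-n}$ is not locally integrable. Theorem 1.4 is the $n$-dimensional form of the theorem of Bonk and Lang. It was proved for sufficiently small $|\mu|(\mathbb R^n)$ in [BHS2]. For a normal conformal metric, $\mu$ is the normalized $Q$-curvature measure. In that setting Wang constructed a parametrization with constants depending on the metric [Wa1], and proved an isoperimetric inequality with constant depending only on $n,\alpha,\beta$ [Wa2]. Theorem 1.4 gives the parametrization itself with this dependence.

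We give two applications. The first concerns scalar curvature and needs no assumption on volume or completeness.

**Corollary 1.5.** *If $g=u^{\frac4{n-2}}g_E$ is a smooth metric on $\mathbb R^n$ with $\|R(g)\|_{L^{n/2}(g)}\le\epsilon\le\epsilon_0(n)$, then $g$ is $(1+C(n)\epsilon)$-bi-Lipschitz to $g_E$.*

The second extends the theorems of Toro and Müller–Šverák to all dimensions.

**Corollary 1.6.** *1) Let $\Sigma^n$ be a complete connected immersed submanifold of $\mathbb R^N$ with $\|A\|_{L^n}\le\epsilon\le\epsilon_0(n,N)$. Then $\Sigma$ is intrinsically $(1+C\epsilon^2)$-bi-Lipschitz to $\mathbb R^n$, and it is the image of a $2$-bi-Lipschitz embedding $\mathbb R^n\to\mathbb R^N$.*

*2) If $\Omega\subset\mathbb R^n$ is open and $w\in W^{2,n}_{loc}(\Omega,\mathbb R)$, then every point of the graph of $w$ has a neighborhood in the graph that is $2$-bi-Lipschitz to an open subset of $\mathbb R^n$.*

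Section 2 collects analytic tools, and Section 3 proves the Circulation Theorem. In Section 4 we introduce the Lipschitz radius and prove Theorem 1.1. Theorems 1.3 and 1.4 are proved in Sections 5 and 6. Section 7 treats submanifolds, and Section 8 gives examples at the borderline exponents.

## 2. Preliminary

Let $\mathcal M$ be the Hardy–Littlewood maximal operator, and put $If(x)=\int|f(y)||x-y|^{1-n}dy$.

**Lemma 2.1.** *Let $1<q<\frac n2$. Then*

$$(If)^2\le C[f]_{q,2}\,\mathcal Mf,\qquad[\mathcal Mf]_{q,2}\le C[f]_{q,2},\qquad\int|f|\xi^2\le C[f]_{q,2}\int|\nabla\xi|^2,$$

*the last for all compactly supported $\xi\in W^{1,2}(\mathbb R^n)$.*

The first is Hedberg's inequality. It follows by optimizing $r$ in $If\le C(r\mathcal Mf+r^{-1}[f]_{q,2})$. The second is in [CF], and the third is the Fefferman–Phong inequality [Fe].

**Lemma 2.2** ([FJM]). *For a ball $D$ and $T\in W^{1,2}(D,\mathbb R^n)$, there is $O\in SO(n)$ such that*

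$$\|DT-O\|_{L^2(D)}\le C(n)\|\operatorname{dist}(DT,SO(n))\|_{L^2(D)}.$$

The John–Nirenberg and Poincaré inequalities give the next statement, in which $u_D$ is the mean of $u$ on $D$.

**Lemma 2.3.** *For each $s>0$ there is $\delta(n,s)>0$ such that $[\nabla u]_{1,1}\le\delta$ implies $\int_De^{s|u-u_D|}\le2|D|$ for all balls $D$.*

We use three standard facts about $K$-quasiconformal homeomorphisms $\phi$ of $\mathbb R^n$ [Re, Ge]. The constants depend only on $n$ and $K$.

- **(Q1)** We have $\max_{|y-x|=r}|\phi(y)-\phi(x)|\le C\min_{|y-x|=r}|\phi(y)-\phi(x)|$. Hence every ball $D'$ lies in $\phi(D)$ for some ball $D$ with $|\phi(D)|\le C|D'|$.
- **(Q2)** There is $s>1$ such that, for all balls $D$,
$$\Big(\frac1{|D|}\int_DJ_\phi^s\Big)^{1/s}\le\frac{C}{|D|}\int_DJ_\phi.\tag{2.1}$$
- **(Q3)** Suppose $\phi_j(0)=0$ and $|\phi_j(D_1)|$ lies between two positive constants. Then a subsequence converges locally uniformly to a quasiconformal homeomorphism, and the derivatives and Jacobians converge weakly.

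We also need Uhlenbeck's gauge theorem in Morrey spaces. The case $q=2$ is due to Meyer–Rivière and Tao–Tian [MeR, TT]. We follow the continuity argument of [Uh].

**Lemma 2.4.** *Let $1<q<\frac n2$. Let $\omega$ be a smooth $\mathfrak{so}(n)$-valued one-form on $\overline D_1$ with curvature $\Omega=d\omega+\omega\wedge\omega$. If $[\Omega]_{q,2}\le\epsilon$ and $0<\epsilon\le\epsilon_1(n,q)$, then there is a smooth map $P:\overline D_1\to SO(n)$ such that $a=P^{-1}dP+P^{-1}\omega P$ satisfies $[a]_{2q,1}\le C\epsilon$.*

*Proof.* Fix $s>n$. Suppose $a\in W^{1,s}(D_1)$ is a one-form with

$$d^*a=0,\qquad a(\nu)=0\ \text{ on }\partial D_1.\tag{2.2}$$

The standard estimates for the Hodge Laplacian with absolute boundary conditions, and for the gradient of its Green form, give $\|a\|_{W^{1,s}}\le C\|da\|_{L^s}$ and $|a|\le CI(da)$. By Lemma 2.1,

$$|a|^2\le C[da]_{q,2}\,\mathcal M(da),\qquad[a]_{2q,1}\le C[da]_{q,2}.\tag{2.3}$$

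Put $\omega_t(x)=t\omega(tx)$ for $0\le t\le1$. By scaling, its curvature satisfies $[\Omega_t]_{q,2}\le\epsilon$. Let $\mathcal T$ be the set of $t$ for which some $P\in W^{2,s}(D_1,SO(n))$ transforms $\omega_t$ into a form $a$ with (2.2) and $[da]_{q,2}\le2\epsilon$. Then $0\in\mathcal T$.

For $t\in\mathcal T$, the identity $da=P^{-1}\Omega_tP-a\wedge a$ and (2.3) give

$$[da]_{q,2}\le\epsilon+C\epsilon^2\le\tfrac32\epsilon,\qquad\|da\|_{L^s}\le\|\Omega_t\|_{L^s}+C\epsilon\|da\|_{L^s}.$$

So $a$ is bounded in $W^{1,s}$ independently of $t$. Since $dP=Pa-\omega_tP$, the map $P$ is bounded in $W^{2,s}$. Thus $\mathcal T$ is closed.

For openness, replace $P$ by $Pe^\xi$, where $\xi\in W^{2,s}$ has mean zero. The linearization of (2.2) is $\xi\mapsto(d^*b,b(\nu))$ with $b=d\xi+[a,\xi]$. It takes values in the space of compatible Neumann data, and it is a compact perturbation of the Neumann isomorphism. If $\xi$ is in its kernel, then $\int\langle b,d\xi\rangle=0$. Extend $\xi$ to $\mathbb R^n$ and apply the last inequality of Lemma 2.1 to $f=|a|^2$. This gives

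$$\|d\xi\|_{L^2}\le C\||a||\xi|\|_{L^2}\le C\epsilon\|d\xi\|_{L^2},$$

so $\xi=0$. The implicit function theorem now solves (2.2) for nearby $t$. The bound $[da]_{q,2}\le2\epsilon$ persists, because $[\,\cdot\,]_{q,2}\le C\|\cdot\|_{L^s(D_1)}$.

Hence $1\in\mathcal T$. Use (2.3), and approximate $P$ in $C^1$ by smooth maps. ∎

## 3. Circulation Theorem

**Theorem 3.1.** *Let $n-1<p<n$, let $Q$ be an open cube or $\mathbb R^n$, and let $\theta$ be a smooth one-form on $Q$ with $[d\theta]_{p,1}<\infty$. Then there is $F\in C^\infty(Q)$ such that*

$$\|dF-\theta\|_{L^\infty(Q)}\le C(n,p)[d\theta]_{p,1}.$$

With the $L^n$ norm on the right, this is due to Bourgain and Brezis [BB]. It is dual to the circulation inequality of [BBM]. Hernandez and Spector [HS] proved the Lorentz space refinement by cutting closed curves into curves of linear growth, and their surgery would also serve here. We make the reduction to such curves by a short induction instead.

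We begin with curves of linear growth. Write $|\gamma|$ for the length of $\gamma$, and $m_\gamma$ for its length measure counted with multiplicity.

**Lemma 3.2.** *If $\gamma\subset Q$ is a closed polygonal curve with $m_\gamma(D_r(x))\le C_0r$ for all $x$ and $r$, then*

$$\Big|\int_\gamma\theta\Big|\le C(n,p,C_0)\,[d\theta]_{p,1}\,|\gamma|.$$

*Proof.* Choose a closed cube $Q'\subset Q$ of side $\ell\le|\gamma|$ containing $\gamma$. For $z\in Q'$, Stokes' theorem on the cone over $\gamma$ with vertex $z$ gives

$$\Big|\int_\gamma\theta\Big|\le\int|x-z|\int_0^1|d\theta|(x+t(z-x))\,dt\,dm_\gamma(x).$$

Averaging over $z$, in polar coordinates about $x$, we obtain

$$\Big|\int_\gamma\theta\Big|\le C\int_{Q'}|d\theta|(y)\,h(y)\,dy,\qquad h(y)=\int|x-y|^{1-n}dm_\gamma(x).$$

Put $r_j=2^{1-j}\sqrt n\,\ell$ for $j\ge0$. On $Q'$ we have $h(y)\le C\sum_jr_j^{1-n}m_\gamma(D_{r_j}(y))$. With $p'=p/(p-1)$,

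$$\int m_\gamma(D_r(y))^{p'}dy\le C(C_0r)^{p'-1}r^n|\gamma|.$$

Since $p>n-1$, it follows that

$$\|h\|_{L^{p'}(Q')}\le C|\gamma|^{1/p'}\sum_jr_j^{1-\frac{n-1}p}\le C|\gamma|^{1/p'}\ell^{1-\frac{n-1}p}.$$

Also $\|d\theta\|_{L^p(Q')}\le C\ell^{\frac np-1}[d\theta]_{p,1}$. The product of these two bounds is at most $C\ell^{1/p}|\gamma|^{1/p'}[d\theta]_{p,1}$, and $\ell\le|\gamma|$. ∎

*Proof of Theorem 3.1.* We may assume $d\theta\ne0$. Fix a closed cube $Q'\subset Q$ and subdivide it into a grid of mesh $h$. For a path $\alpha$ along edges of the grid, let $\bar\alpha$ be a shortest grid path with the same initial and final points. Call a path *taut* if $|\alpha|\le2|\bar\alpha|$ for each of its subpaths $\alpha$. Shortest paths are taut.

A taut path has linear growth with a dimensional constant. Indeed, let $r\ge h$. All its edges meeting $D_r(x)$ lie between its first and last vertices in $D_{2r}(x)$, so their total length is at most $8\sqrt n\,r$. In particular, at most $8\sqrt n$ edges meet a ball of radius $r<h$, and each contributes at most $2r$ to the length in that ball.

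By Lemma 3.2 there is therefore $C_1(n,p)$ such that

$$\Big|\int_\gamma\theta\Big|\le C_1[d\theta]_{p,1}|\gamma|\tag{3.1}$$

for every closed path $\gamma$ composed of at most three taut paths. Put $\Lambda=4C_1[d\theta]_{p,1}$, and define the cost of a path by

$$c(\alpha)=\int_\alpha\theta+\Lambda|\alpha|.$$

**Claim:** every closed grid path has nonnegative cost.

Otherwise, choose a closed path $\gamma$ of negative cost with the least number of edges. We prove that $|\alpha|\le2|\bar\alpha|$ for every subpath $\alpha$ of $\gamma$, by induction on the number of edges of $\alpha$.

There is nothing to prove if $|\bar\alpha|=|\alpha|$. If $|\bar\alpha|<|\alpha|$, replacing $\alpha$ by $\bar\alpha$ in $\gamma$ produces a shorter closed path, whose cost is nonnegative. Hence $c(\alpha)<c(\bar\alpha)$. By induction, $\alpha$ consists of a taut path and one more edge. So (3.1) applies to $\alpha$ followed by the reverse of $\bar\alpha$, and

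$$\Lambda(|\alpha|-|\bar\alpha|)<\int_{\bar\alpha}\theta-\int_\alpha\theta\le\frac\Lambda4(|\alpha|+|\bar\alpha|)\le\frac\Lambda2|\alpha|.$$

This completes the induction. Taking $\alpha=\gamma$, for which $|\bar\alpha|=0$, gives a contradiction and proves the claim.

Let $F_h(x)$ be the least cost of a path from a fixed vertex to $x$. It is finite by the claim. For adjacent vertices $x,y$, using the edge in both directions gives

$$\Big|F_h(y)-F_h(x)-\int_{[x,y]}\theta\Big|\le\Lambda h.$$

After subtracting constants, let $h\to0$ and then let $Q'$ exhaust $Q$. The Arzelà–Ascoli theorem gives a locally Lipschitz function $F_0$ with $|\partial_iF_0-\theta_i|\le\Lambda$ a.e. for each $i$.

Finally, put $F=\sum_j\chi_j\,(F_0*\varrho_{\tau_j})$, where $\{\chi_j\}$ is a locally finite partition of unity and $\varrho$ is a mollifier. Since $\theta$ and $F_0$ are continuous, sufficiently small $\tau_j$ give $|dF-\theta|\le2\sqrt n\,\Lambda$. ∎

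## 4. Lipschitz radius

In this section we assume $\frac{n-1}2<q<\frac n2$. By Hölder's inequality this loses no generality.

**Definition 4.1.** An *$(r,L)$-chart at $x$* is a smooth embedding $\Phi:\overline D_r\to M$ with $\Phi(0)=x$ and $L^{-2}g_E\le\Phi^*g\le L^2g_E$. The *Lipschitz radius* $\rho(x)$ is the supremum of the $r$ for which an $(r,2)$-chart at $x$ exists.

The function $\rho$ has a positive lower bound on each compact set. If $D_s(y)\subset D_r$, comparison of lengths gives

$$B_{s/L}(\Phi(y))\subset\Phi(D_s(y))\subset B_{Ls}(\Phi(y)).\tag{4.1}$$

It also shows that $\Phi$ is $L$-bi-Lipschitz on $D_{r/3}$ for the distance of $M$.

**Lemma 4.2.** *Let $B_r(x)$ have compact closure, and let $F:B_r(x)\to\mathbb R^n$ be smooth with $L^{-2}g\le F^*g_E\le L^2g$. Then there is an $(r',L)$-chart at $x$ for every $r'<r/L$.*

*Proof.* Lift the segments of length $r'$ issuing from $F(x)$ through the local diffeomorphism $F$. The lifts have length at most $Lr'<r$, so they exist. They define a smooth map $\Phi$ with $F(\Phi(y))=F(x)+y$, and this identity shows that $\Phi$ is an embedding. ∎

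The next lemma is our $\epsilon$-regularity statement.

**Lemma 4.3.** *There are positive constants $\epsilon_2,c_0,C$, depending only on $n$ and $q$, with the following property. Suppose there is an $(r,2)$-chart at $x$, and the curvature condition in (1.1) holds with $0<\epsilon\le\epsilon_2$ on the balls $B_s(y)$ with $d(x,y)+s\le r$. Then there is a $(c_0r,1+C\epsilon)$-chart at $x$.*

*Proof.* Scale so that $r=10$, and identify $D_{10}$ with its image. For $y\in D_1$ and $s\le2$, (4.1) gives $D_s(y)\subset B_{2s}(y)\subset D_{4s}(y)$. Thus $\operatorname{vol}B_{2s}(y)\le Cs^n$, and $[Rm]_{q,2}\le C\epsilon$ on $D_1$.

Apply Lemma 2.4 to the Levi-Civita connection in any orthonormal coframe on $\overline D_1$. We obtain an orthonormal coframe $\theta=(\theta^1,\dots,\theta^n)$ whose connection form $a$ satisfies $[a]_{2q,1}\le C\epsilon$. Since $d\theta=-a\wedge\theta$ and $|\theta|\le C$,

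$$[d\theta^i]_{2q,1}\le C\epsilon .$$

Now $2q>n-1$. On a cube inscribed in $D_1$, Theorem 3.1 gives functions $F^i$ with $|dF^i-\theta^i|\le C\epsilon$. As $g=\sum(\theta^i)^2$, the map $F=(F^1,\dots,F^n)$ satisfies $|F^*g_E-g|_g\le C\epsilon$. Apply Lemma 4.2. ∎

The improved charts are smaller than the original ones, so we must be able to glue them. Their transition maps can spiral, and need not be $C^1$-close to isometries. We first smooth them at a variable scale, as in the extension theory of maps close to isometries [TV].

**Lemma 4.4.** *Suppose $(M_k,g_k,x_k)$ converges to $(\mathbb R^n,0)$ in the pointed Gromov–Hausdorff sense, and $B_{100}(x_k)$ has compact closure. Suppose every point of this ball has an $(r_0,L_k)$-chart, where $r_0>0$ is fixed and $L_k\to1$. Then $\rho(x_k)\ge3$ along a subsequence.*

*Proof.* Let $\psi_k:B_{100}(x_k)\to\mathbb R^n$ be Gromov–Hausdorff approximations. Write $K_\delta$ for the open $\delta$-neighborhood of $K$. Call a compact set $K\subset D_{20}$ *good* if, for some $\delta>0$ and along a subsequence, there are smooth maps $F_k$ on open sets containing $\psi_k^{-1}(K_\delta)$ such that

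$$|F_k^*g_E-g_k|_{g_k}\to0,\qquad|F_k-\psi_k|\to0$$

uniformly. The empty set is good. Put $a=\min\{r_0/20,1\}$. We show that if $K$ is good and $z\in\overline D_{10}$, then $K\cup\overline D_a(z)$ is good.

Take charts at points converging to $z$, and compose them with rigid motions. Along a subsequence this gives embeddings $\Phi_k:D_{4a}(z)\to M_k$, with distortion tending to $1$, such that $\psi_k\circ\Phi_k\to\mathrm{id}$. On $K_{\delta/2}\cap D_{4a}(z)$ the maps $T_k=F_k\circ\Phi_k$ satisfy

$$T_k\to\mathrm{id},\qquad\operatorname{dist}(DT_k,O(n))\to0$$

uniformly.

Choose cut-off functions $\chi_1,\chi_2\in C_c^\infty(D_{3a}(z),[0,1])$ with $\chi_2=1$ on $D_{2a}(z)$ and $\chi_1=1$ near $\operatorname{supp}\chi_2$. Fix $0<\tau<\min\{\delta/4,a\}$, put $\sigma=\tau\chi_1$, and let $\varrho$ be a radial mollifier supported in $D_1$. On $K_{\delta/4}\cap D_{4a}(z)$ define

$$S_k(y)=\int T_k(y+\sigma(y)w)\varrho(w)\,dw.$$

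Then

$$DS_k(y)=\int DT_k(y+\sigma(y)w)\,(\mathrm{Id}+w\otimes\nabla\sigma(y))\,\varrho(w)\,dw.$$

If $\sigma(y)=0$, then $\nabla\sigma(y)=0$ and $DS_k(y)=DT_k(y)$. If $\sigma(y)>0$, then $\det DT_k$ has constant sign on $D_{\sigma(y)}(y)$. By Lemma 2.2, $DT_k$ is close in mean on this ball to a single orthogonal matrix, uniformly in $y$. Since $\int w\varrho(w)\,dw=0$, we conclude in both cases that $\operatorname{dist}(DS_k,O(n))\to0$ uniformly.

Near $\operatorname{supp}\chi_2$ the function $\sigma$ equals $\tau$, so $S_k\to\mathrm{id}$ in $C^1$ there. Hence the maps

$$\widetilde T_k=\chi_2\,\mathrm{id}+(1-\chi_2)S_k$$

also converge to the identity, with derivatives approaching $O(n)$. They equal $T_k$ outside $D_{3a}(z)$, and they extend by the identity to all of $D_{2a}(z)$.

Use $\widetilde T_k\circ\Phi_k^{-1}$ where it is defined, and use $F_k$ outside $\Phi_k(\overline D_{3a}(z))$. The two agree on their overlap. The resulting maps show that $K\cup\overline D_a(z)$ is good, with $\delta$ replaced by $\min\{\delta/8,a/2\}$.

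After finitely many steps, $\overline D_{10}$ is good. Apply Lemma 4.2 to $F_k$ on $B_9(x_k)$. ∎

We now run the blow-up argument of [LZ] for the Lipschitz radius.

**Proposition 4.5.** *There are positive constants $\epsilon_0$ and $\lambda_0$, depending only on $n,q,\kappa$, such that the hypotheses of Theorem 1.1 imply $\rho(o)\ge\lambda_0R$.*

*Proof.* Otherwise there are examples with $R=1$, $\epsilon_k\to0$ and

$$0<\lambda_k:=\inf_{x\in B_1(o_k)}\frac{\rho(x)}{1-d(o_k,x)}\to0.$$

Choose $x_k$ at which the quotient is at most $2\lambda_k$. Rescale distances so that $\lambda_k(1-d(o_k,x_k))$ becomes $1$. In the new metric,

$$\rho(x_k)\le2,\qquad\rho(x)\ge1-\lambda_kd(x_k,x),$$

and (1.1) holds whenever $d(x_k,x)+r\le1/\lambda_k$. By Lemma 4.3, every point of $B_{1/(2\lambda_k)}(x_k)$ has a $(c_0/4,1+C\epsilon_k)$-chart.

These charts bound the covering numbers of balls. So a subsequence converges in the pointed Gromov–Hausdorff sense to a complete length space $X$. The charts converge on smaller balls to isometries, and their Jacobians tend to $1$. Thus $X$ is a complete flat manifold, and its balls about the base point have volume at least $\kappa r^n$ for all $r$.

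Write $X=\mathbb R^n/G$. A nontrivial element of $G$ has no fixed point, so it translates some line and has a slab as a fundamental domain. The volume growth of $X$ would then be $O(r^{n-1})$. Hence $X=\mathbb R^n$, and Lemma 4.4 contradicts $\rho(x_k)\le2$. ∎

*Proof of Theorem 1.1.* Proposition 4.5 and Lemma 4.3 give a $(c'R,1+C\epsilon)$-chart at $o$. By (4.1), its inverse is defined on $B_{c'R/2}(o)$, and this is the required map $F$.

In the complete case, let $R\to\infty$. The charts are $(1+C\epsilon)$-bi-Lipschitz on $D_{c'R/3}$, so a subsequence converges to a $(1+C\epsilon)$-bi-Lipschitz map $\mathbb R^n\to M$. It is onto by (4.1). ∎

## 5. The proof of Theorem 1.3

We first see how Morrey norms change under quasiconformal maps.

**Lemma 5.1.** *Let $1<p_1<n$ and $s>1$, and define $p_2\in(p_1,n)$ by $\frac{p_1}{p_2}=1-\frac{n-p_1}{sn}$. Let $\phi$ be $K$-quasiconformal, locally bi-Lipschitz off a finite set, and satisfy (2.1) with constant $C'$. Then*

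$$[\nabla(u\circ\phi^{-1})]_{p_1,1}\le C(n,K,p_1,s,C')\,[\nabla u]_{p_2,1}.$$

*Proof.* Given a ball $D'$, choose $D$ as in (Q1). By a change of variables, Hölder's inequality and (2.1),

$$\int_{D'}|\nabla(u\circ\phi^{-1})|^{p_1}\le C\int_D|\nabla u|^{p_1}J_\phi^{1-\frac{p_1}n}\le C|D|^{1-\frac{p_1}n}[\nabla u]_{p_2,1}^{p_1}\Big(\frac{|\phi(D)|}{|D|}\Big)^{1-\frac{p_1}n}.$$

The right side is at most $C[\nabla u]_{p_2,1}^{p_1}|D'|^{1-p_1/n}$. The finite exceptional set is removable for Sobolev functions. ∎

*Proof of Theorem 1.3, 1).* Fix $p_1\in(n-1,p)$, and choose $s$ so large that $p_2\le p$.

**Case 1.** $u$ is smooth and bounded.

Suppose that, for some $t\in[0,1]$, a smooth diffeomorphism $\phi$ satisfies (1.2) for $tu$ with $L=2$. Then $J_\phi$ is comparable to $e^{ntu}$. For small $\epsilon_0$, Lemma 2.3 gives (2.1) with our exponent $s$ and a dimensional constant. By Lemma 5.1, $v=u\circ\phi^{-1}$ satisfies $[\nabla v]_{p_1,1}\le C\epsilon$.

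The forms $\theta^i=(\phi^{-1})^*(e^{tu}dx^i)$ are bounded by $2$, and $d\theta^i=t\,dv\wedge\theta^i$. Theorem 3.1 gives a smooth map $F$ on $\mathbb R^n$ with $|dF^i-\theta^i|\le C\epsilon$. So $F\circ\phi$ satisfies the inequalities (1.2) for $tu$ with $L=1+C\epsilon\le\frac32$. It is a local diffeomorphism, and it pulls $g_E$ back to a complete metric. Hence it is a covering of $\mathbb R^n$, and so a diffeomorphism.

The same map satisfies (1.2) for $t'u$ with $L=2$ as long as $|t'-t|\,\|u\|_{L^\infty}\le\log\frac43$. Starting from the identity at $t=0$, we reach $t=1$ in finitely many steps. One more improvement gives $L=1+C\epsilon$.

**Case 2.** $u$ is arbitrary.

Truncate and mollify $u$ to obtain smooth bounded functions $u_j\to u$ in $L^1_{loc}$ with $[\nabla u_j]_{p,1}\le\epsilon$. By Lemma 2.3, $e^{u_j}\to e^u$ in $L^n_{loc}$. Let $\phi_j$ be the maps from Case 1, normalized by $\phi_j(0)=0$, and put $L=1+C\epsilon$.

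By (Q3), a subsequence converges to a quasiconformal map $\phi$ whose operator norm and Jacobian satisfy

$$|D\phi|\le Le^u,\qquad J_\phi\ge L^{-n}e^{nu}.$$

The least singular value of $D\phi$ is therefore at least $L^{1-2n}e^u$. ∎

*Proof of Theorem 1.3, 2).* Fix $p\in(n-1,n)$ and $\eta>0$. Let $E$ be the union of the intervals $[j,j+1)$, $j\in\mathbb Z$, for which $\int_{\{j\le u<j+1\}}|\nabla u|^n>\eta$. Then $|E|\le\Lambda^n/\eta$. Put

$$b=\int_0^u\mathbf 1_E(t)\,dt,\qquad u_1=u-b.$$

We have $|b|\le\Lambda^n/\eta$ and $\nabla u_1=\mathbf 1_{\{u\notin E\}}\nabla u$ a.e.

Let $D$ be a ball of radius $r$, let $T\ge1$, and put $G=\{x\in D:|u-u_D|\le T\}$. Then $\int_G|\nabla u_1|^n\le(2T+2)\eta$. The Poincaré inequality gives $|D\setminus G|\le C(\Lambda/T)^n|D|$. By Hölder's inequality,

$$r^{p-n}\int_D|\nabla u_1|^p\le C(T\eta)^{p/n}+C\Lambda^p(\Lambda/T)^{n-p}.$$

Choose $T$ large and then $\eta$ small, depending only on $n$ and $\Lambda$. By 1), $u_1$ is $2$-flat. Hence $u$ is $2e^{\Lambda^n/\eta}$-flat. ∎

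*Proof of Corollary 1.5.* We have $-\Delta u=Vu$, where $V=\frac{n-2}{4(n-1)}R(g)u^{\frac4{n-2}}$ satisfies $\|V\|_{L^{n/2}(\mathbb R^n)}\le\epsilon$. The operator $\nabla(-\Delta)^{-1}$ maps $L^{n/2}$ to $L^n$. By the contraction principle, the equation

$$X=\nabla(-\Delta)^{-1}(|X|^2+V)$$

has a solution $X=\nabla v$ with $\|X\|_{L^n}\le C\epsilon$.

All powers of $u_0=e^v$ are locally integrable, and $-\Delta u_0=Vu_0$. So $u_0$ is smooth and positive. By Lemma 2.3, $u_0^2$ is an $A_2$ weight. The positive function $u/u_0$ solves $\operatorname{div}(u_0^2\nabla(u/u_0))=0$ on $\mathbb R^n$. Nonnegative solutions of such an equation satisfy a scale-invariant Harnack inequality [FKS], so $u/u_0$ is constant.

Thus $\|\nabla\log u\|_{L^n}\le C\epsilon$. Apply Theorem 1.3, 1) to $\frac2{n-2}\log u$. ∎

## 6. Bubble tree and the proof of Theorem 1.4

We first replace $\mu$ by a bounded number of atoms.

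**Lemma 6.1.** *Let $\mu$ be as in Theorem 1.4, and let $\eta>0$. There is a measure $\nu=\sum_im_i\delta_{y_i}$ with at most $N(n,\eta,\beta)$ atoms such that every partial sum of the $m_i$ lies in $[-\beta,\alpha]$, and*

$$[\nabla(u_\mu-u_\nu)]_{p,1}\le C(n,p,\beta)\,\eta^{1-\frac1n}\qquad\text{for all }1\le p<n.$$

*Proof.* By the Vapnik–Chervonenkis theorem [VC], any probability measure on $\mathbb R^n$ can be approximated, uniformly on all open balls, by an average of point masses. Their number depends only on $n$ and the accuracy. Apply this to the normalizations of $\mu^+$ and $\mu^-$. We obtain $\nu$ with the stated partial sums and with $|(\mu-\nu)(D)|\le\eta$ for all open balls $D$.

Put $\sigma=|\mu|+|\nu|$. For a unit vector $e$ and $t>0$, the set

$$D_t^\pm=\Big\{y:\pm\frac{(y-x)\cdot e}{|y-x|^2}>t\Big\}$$

is an open ball contained in $D_{1/t}(x)$. Hence, for a.e. $x$,

$$\begin{aligned}|\partial_e(u_\mu-u_\nu)(x)|&=\Big|\int_0^\infty\big((\mu-\nu)(D_t^+)-(\mu-\nu)(D_t^-)\big)\,dt\Big|\\&\le2\int_0^\infty\min\{\eta,\,Ct^{-n}\mathcal M\sigma(x)\}\,dt\le C\eta^{1-\frac1n}(\mathcal M\sigma(x))^{\frac1n}.\end{aligned}$$

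Since $\mathcal M\sigma$ is in weak $L^1$, the gradient has weak $L^n$ norm at most $C(n,\beta)\eta^{1-1/n}$. This norm controls $[\,\cdot\,]_{p,1}$ for $p<n$. ∎

Next we arrange the atoms in a tree of bubbles joined by necks. It is essential that the constant $L_0$ below does not depend on $N$.

**Lemma 6.2.** *For $\nu$ as above we can write $u_\nu=u_0+b$, where $\|b\|_{L^\infty}\le C(N,\beta)$ and $u_0$ is $L_0$-flat with $L_0=\max\{(1-\alpha)^{-1},1+\beta\}$. The corresponding map is locally bi-Lipschitz off the atoms.*

*Proof.* We may assume that the $y_i$ are distinct. Remove from $(0,\infty)$ the intervals $[d/4,4d]$, where $d$ runs over the distances between distinct atoms. Let $(a_j,b_j)$, $1\le j\le J$, be the remaining intervals in increasing order. Then

$$a_1=0,\quad b_J=\infty,\quad J\le N^2,\quad a_{j+1}\ge16b_j,\quad\sum_{j<J}\log\frac{a_{j+1}}{b_j}\le N^2\log16.$$

Each distance between atoms is at most $a_j/4$ or at least $4b_j$. So, at level $j$, the atoms split into clusters of diameter at most $a_j/4$ and mutual distance at least $4b_j$. For each cluster $Z$, choose an atom $y_Z\in Z$, and let $m_Z\in[-\beta,\alpha]$ be its total mass.

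The *outer balls* $D_{b_j}(y_Z)$ of level $j$ are disjoint. Every outer ball of a lower level lies in an *inner ball* $D_{a_j}(y_Z)$ of level $j$, because $a_j/4+a_j/16<a_j$. The necks are the annuli $D_{b_j}(y_Z)\setminus D_{a_j}(y_Z)$.

Put $\kappa_j(r)=b_j^{-1}\min\{\max\{r,a_j\},b_j\}$ for $j<J$, and $\kappa_J(r)=\max\{r,a_J\}$. Define

$$u_0(x)=c-\sum_j\sum_{Z\text{ of level }j}m_Z\log\kappa_j(|x-y_Z|).$$

The function $\log r-\sum_j\log\kappa_j(r)$ has oscillation at most $N^2\log16$. For $y_i\in Z$, replacing $y_i$ by $y_Z$ changes $\log\kappa_j(|x-y_i|)$ by at most $\log\frac54$. Thus a suitable constant $c$ makes $|u_\nu-u_0|\le C(N,\beta)$.

Define $\phi_j$ on each outer ball of level $j$ by

$$\phi_j(x)=y_Z+\kappa_j(|x-y_Z|)^{-m_Z}(x-y_Z),$$

and let $\phi_j$ be the identity elsewhere. Since $m_Z<1$, this is a homeomorphism preserving each outer ball. On an inner ball it is a similarity. On a neck its singular values are $\kappa_j^{-m_Z}$ and $(1-m_Z)\kappa_j^{-m_Z}$.

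Put $\phi=e^c\,\phi_J\circ\dots\circ\phi_1$. The maps of level below $j$ preserve each inner ball of level $j$ and fix all points outside these balls. So they do not change the value of the factor $\kappa_j^{-m_Z}$. Also, every point lies in at most one neck. By the chain rule, the singular values of $D\phi$ are $e^{u_0}$ and, on a neck, $(1-m_Z)e^{u_0}$. This proves (1.2) with $L=L_0$. ∎

*Proof of Theorem 1.4.* Fix $p_1=n-\frac12$. The map $\phi$ of Lemma 6.2 has dilatation bounded in terms of $n,\alpha,\beta$, whatever $\eta$ is. By (Q2), the exponent $p_2<n$ and the constant in Lemma 5.1 depend only on $n,\alpha,\beta$. With $u_1=u_\mu-u_\nu$, Lemma 6.1 gives

$$[\nabla(u_1\circ\phi^{-1})]_{p_1,1}\le C(n,\alpha,\beta)\,\eta^{1-\frac1n}.$$

Choose $\eta(n,\alpha,\beta)$ so small that, by Theorem 1.3, $u_1\circ\phi^{-1}$ is $2$-flat. Let $\psi$ be the corresponding map. Then $\psi\circ\phi$ shows that $u_0+u_1$ is $2L_0$-flat. Finally $u_\mu=u_0+u_1+b$, and the bound for $b$ now depends only on $n,\alpha,\beta$. ∎

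## 7. Submanifolds with small $\int|A|^n$

*Proof of Corollary 1.6, 1).* The Michael–Simon inequality [MSi] states that

$$\|\zeta\|_{L^{n/(n-1)}}\le C\int_\Sigma(|\nabla\zeta|+|H||\zeta|)$$

for compactly supported $\zeta$. For small $\epsilon$, Hölder's inequality absorbs the last term. Testing with functions of the distance gives $V(r)^{(n-1)/n}\le CV'(r)$ for the volume $V(r)$ of a ball. Hence $V(r)\ge\kappa r^n$ for all $r$.

The Gauss equation gives $\|Rm\|_{L^{n/2}}\le C\epsilon^2$. By Corollary 1.2, there is an intrinsically $(1+C\epsilon^2)$-bi-Lipschitz homeomorphism $\mathbb R^n\to\Sigma$. Let $f:\mathbb R^n\to\mathbb R^N$ be its composition with the immersion. It remains to bound $|f(x)-f(y)|$ below. By scaling, assume $|x-y|=1$, and put $D=D_2(x)$.

Let $\tau(z)$ be the oriented tangent plane at $f(z)$. Since $\|\nabla\tau\|_{L^n}\le C\epsilon$, the Poincaré inequality gives an oriented plane $\tau_0$ with $\|\tau-\tau_0\|_{L^2(D)}\le C\epsilon$. Let $\pi$ be the orthogonal projection onto $\tau_0\cong\mathbb R^n$. Then

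$$\operatorname{dist}(D(\pi\circ f),SO(n))\le C(\epsilon^2+|\tau-\tau_0|)\quad\text{a.e.}$$

By Lemma 2.2, $\pi\circ f$ is within $C\epsilon$ of a rigid motion in $L^1(D)$. Both maps are $2$-Lipschitz, so their uniform distance on $D$ is at most $C\epsilon^{1/(n+1)}$. Therefore

$$|f(x)-f(y)|\ge1-C\epsilon^{1/(n+1)}\ge\tfrac12.\qquad∎$$

*Proof of Corollary 1.6, 2).* The function $w$ is continuous. Given $x_0\in\Omega$, choose $r$ with $\|\nabla^2w\|_{L^n(D_{2r}(x_0))}$ small. The Poincaré inequality gives an affine function $l$ and a cut-off function $\chi$ such that $w_1=l+\chi(w-l)$ equals $w$ on $D_r(x_0)$ and $\|\nabla^2w_1\|_{L^n(\mathbb R^n)}\le\epsilon_0$.

Let $w_j$ be mollifications of $w_1$. Their graphs are complete, and

$$|A|^n\,dV\le|\nabla^2w_j|^n(1+|\nabla w_j|^2)^{\frac{1-n}2}dx\le|\nabla^2w_j|^n\,dx.$$

By 1), they have $2$-bi-Lipschitz parametrizations $f_j$, which we normalize by $f_j(0)=(x_0,w_j(x_0))$. Since $w_j\to w_1$ uniformly, a subsequence of $f_j$ converges to a $2$-bi-Lipschitz parametrization of the graph of $w_1$. ∎

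## 8. Examples at the borderline exponents

We use metrics with a shortcut along a line, as in [LNN]. Write $x=(y,t)\in\mathbb R^{n-1}\times\mathbb R$. Fix a smooth nondecreasing function $\zeta$ equal to $-1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For $W,T>1$ put

$$u(y)=\zeta(T^{-1}\log|y|)\log W.$$

Then $e^u=1/W$ near the axis, $e^u=1$ for $|y|\ge1$, and $|y||\nabla u|+|y|^2|\nabla^2u|\le C(W)/T$. Consequently,

$$\int_{\mathbb R^{n-1}}|\nabla u|^{n-1}dy\le C(W)T^{2-n},\qquad\int_{\mathbb R^{n-1}}(|\nabla^2u|+|\nabla u|^2)^{\frac{n-1}2}dy\le C(W)T^{\frac{3-n}2}.\tag{8.1}$$

**Theorem 1.3, 1) fails for $p=n-1$.** By (8.1), $[\nabla u]_{n-1,1}\to0$ as $T\to\infty$ for each fixed $W$. If $\phi$ satisfies (1.2), then $|\phi(0,2)-\phi(0,0)|\le2L/W$, whereas $|\phi(D_2)|\ge c(n)L^{-n}$. By (Q1), $W\le C(n,L)$. Since $W$ is arbitrary, no uniform bound on $L$ is possible.

**Theorem 1.1 fails for $q=\frac{n-1}2$ when $n\ge4$.** Let $g=dy^2+e^{2u}dt^2$. This metric is $W$-bi-Lipschitz to $g_E$, and $|Rm|\le C(|\nabla^2u|+|\nabla u|^2)$. By (8.1), for any $W$ and $\epsilon$, the curvature condition in (1.1) holds on all balls once $T$ is large.

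Every ball of radius $r$ contains a ball of radius $r/4$ whose center has $|y|\ge r/2$. For large $T$, the oscillation of $u$ on the smaller ball is at most $1$. So the volume condition holds with $\kappa=\kappa(n)$.

However, $B_4(0)$ contains $\{|y|\le2,\ |t|\le W\}$, and so has volume at least $c(n)W$. Any bi-Lipschitz homeomorphism onto $\mathbb R^n$ therefore has constant at least $c(n)W^{1/(2n)}$, which is arbitrarily large.

## References

[ACT] C. Aldana, G. Carron, S. Tapie, *$A_\infty$ weights and compactness of conformal metrics under $L^{n/2}$ curvature bounds*, Anal. PDE 14 (2021).

[An] M. Anderson, *Convergence and rigidity of manifolds under Ricci curvature bounds*, Invent. Math. 102 (1990).

[BB] J. Bourgain, H. Brezis, *New estimates for elliptic equations and Hodge type systems*, J. Eur. Math. Soc. 9 (2007).

[BBM] J. Bourgain, H. Brezis, P. Mironescu, *$H^{1/2}$ maps with values into the circle*, Publ. Math. IHÉS 99 (2004).

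[BHS1] M. Bonk, J. Heinonen, E. Saksman, *The quasiconformal Jacobian problem*, Contemp. Math. 355 (2004).

[BHS2] M. Bonk, J. Heinonen, E. Saksman, *Logarithmic potentials, quasiconformal flows, and $Q$-curvature*, Duke Math. J. 142 (2008).

[BL] M. Bonk, U. Lang, *Bi-Lipschitz parameterization of surfaces*, Math. Ann. 327 (2003).

[Ca] G. Carron, *Euclidean volume growth for complete Riemannian manifolds*, Milan J. Math. 88 (2020).

[CCL] P.-Y. Chan, E. Chen, M.-C. Lee, *Ricci flow smoothing for locally collapsing manifolds*, Calc. Var. PDE 61 (2022).

[CF] F. Chiarenza, M. Frasca, *Morrey spaces and Hardy–Littlewood maximal function*, Rend. Mat. Appl. 7 (1987).

[CHL] P.-Y. Chan, S. Huang, M.-C. Lee, *Manifolds with small curvature concentration*, Ann. PDE 10 (2024).

[DLX] C. Dong, Y. Li, K. Xu, *$W^{1,p}$-metrics and conformal metrics with $L^{n/2}$-bounded scalar curvature*, preprint.

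[DS] G. David, S. Semmes, *Strong $A_\infty$ weights, Sobolev inequalities and quasiconformal mappings*, in Analysis and Partial Differential Equations, Dekker, 1990.

[Fe] C. Fefferman, *The uncertainty principle*, Bull. Amer. Math. Soc. 9 (1983).

[FJM] G. Friesecke, R. James, S. Müller, *A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity*, Comm. Pure Appl. Math. 55 (2002).

[FKS] E. Fabes, C. Kenig, R. Serapioni, *The local regularity of solutions of degenerate elliptic equations*, Comm. PDE 7 (1982).

[Fu] J. Fu, *Bi-Lipschitz rough normal coordinates for surfaces with an $L^1$ curvature condition*, Indiana Univ. Math. J. 47 (1998).

[Ge] F. Gehring, *The $L^p$-integrability of the partial derivatives of a quasiconformal mapping*, Acta Math. 130 (1973).

[HK] J. Heinonen, S. Keith, *Flat forms, bi-Lipschitz parametrizations, and smoothability of manifolds*, Publ. Math. IHÉS 113 (2011).

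[HS] F. Hernandez, D. Spector, *Fractional integration and optimal estimates for elliptic systems*, Calc. Var. PDE 63 (2024).

[HSu] J. Heinonen, D. Sullivan, *On the locally branched Euclidean metric gauge*, Duke Math. J. 114 (2002).

[LNN] M.-C. Lee, A. Naber, R. Neumayer, *$d_p$-convergence and $\epsilon$-regularity theorems for entropy and scalar curvature lower bounds*, Geom. Topol. 27 (2023).

[LZ] Y. Li, Z. Zhou, *Conformal metric sequences with integral-bounded scalar curvature*, arXiv, June 2017.

[MeR] Y. Meyer, T. Rivière, *A partial regularity result for a class of stationary Yang–Mills fields in high dimension*, Rev. Mat. Iberoam. 19 (2003).

[MR] D. Martino, T. Rivière, *Construction of harmonic coordinates for weak immersions*, preprint, 2025.

[MS] S. Müller, V. Šverák, *On surfaces of finite total curvature*, J. Differential Geom. 42 (1995).

[MSi] J. Michael, L. Simon, *Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$*, Comm. Pure Appl. Math. 26 (1973).

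[Pe] P. Petersen, *Convergence theorems in Riemannian geometry*, in Comparison Geometry, MSRI Publ. 30, 1997.

[Re] Yu. Reshetnyak, *Space Mappings with Bounded Distortion*, Amer. Math. Soc., 1989.

[To1] T. Toro, *Surfaces with generalized second fundamental form in $L^2$ are Lipschitz manifolds*, J. Differential Geom. 39 (1994).

[To2] T. Toro, *Geometric conditions and existence of bi-Lipschitz parameterizations*, Duke Math. J. 77 (1995).

[TT] T. Tao, G. Tian, *A singularity removal theorem for Yang–Mills fields in higher dimensions*, J. Amer. Math. Soc. 17 (2004).

[TV] P. Tukia, J. Väisälä, *Extension of embeddings close to isometries or similarities*, Ann. Acad. Sci. Fenn. 9 (1984).

[Uh] K. Uhlenbeck, *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. 83 (1982).

[VC] V. Vapnik, A. Chervonenkis, *On the uniform convergence of relative frequencies of events to their probabilities*, Theory Probab. Appl. 16 (1971).

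[Wa1] Y. Wang, *The isoperimetric inequality and quasiconformal maps on manifolds with finite total $Q$-curvature*, Int. Math. Res. Not. (2012).

[Wa2] Y. Wang, *The isoperimetric inequality and $Q$-curvature*, Adv. Math. 281 (2015).

[Xu] K. Xu, *Compactness of isospectral conformal metrics on 4-manifolds*, arXiv:1911.13100.

[Ya] D. Yang, *Convergence of Riemannian manifolds with integral bounds on curvature I, II*, Ann. Sci. École Norm. Sup. 25 (1992).
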